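\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bP{{\mathbb P}}
\def\qz{{\bQ/\bZ}}
\def\nz{{\bZ/n\bZ}}
\def\zl{{\bZ_\ell}}
\def\ql{{\bQ_\ell}}
\def\Lam{\Lambda}
\def\cH{{\mathcal H}}
\def\an{{\mathrm{an}}}
\def\et{{\text{\rm\'et}}}
\def\Hom{{\mathrm{Hom}}}
\def\Spec{{\mathrm{Spec}}}
\def\tX{\widetilde X}

\begin{document}

\title{Kato conjecture and Berkovich spaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Jannsen and Saito on the Kato homology
of smooth projective varieties over a finite field. It does not use resolution
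of singularities, and so yields Kato's conjecture over finite fields in all
degrees, the $p$-part included. We identify the Kato homology of an arbitrary
variety with the Borel--Moore homology of its Berkovich space for the trivial
absolute value. For a smooth proper variety this space is contractible.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a finite field $F$ of characteristic $p$. Schemes over a field are assumed
separated and of finite type. A \emph{homology theory} $T$ consists of abelian
groups $T_a(X)$, covariant for proper morphisms and contravariant for open
immersions, together with functorial localization sequences
$$\cdots\to T_a(Z)\to T_a(X)\to T_a(X-Z)\overset{\partial}{\to}T_{a-1}(Z)\to\cdots$$
for $Z$ closed in $X$. For $x\in X$, write $\dim x$ for the dimension of
$\overline{\{x\}}$, and $T_a(x)$ for the direct limit of $T_a$ over the dense
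open subsets of $\overline{\{x\}}$. Bloch and Ogus \cite{BO} attach to $T$ the
niveau spectral sequence
\begin{equation}\label{niveau}
E^1_{a,b}=\bigoplus_{\dim x=a}T_{a+b}(x)\ \Rightarrow\ T_{a+b}(X).
\end{equation}
Take for $T$ the theory $H_a(X,\nz)=\Hom(H^a_c(X_\et,\nz),\qz)$, which is
\'etale homology shifted by one. Then the rows $b<0$ vanish, and the row $b=0$
is, up to sign, Kato's complex
$$\cdots\to\bigoplus_{\dim x=a}H^{a+1}(\kappa(x),\nz(a))\to\cdots\to
\bigoplus_{\dim x=0}H^1(\kappa(x),\nz)$$
(see \cite{JSS}; the $p$-part of $\nz(a)$ is a logarithmic de Rham--Witt sheaf
placed in degree $a$). We denote its homology by $KH_a(X,\nz)$, and the direct
limit over $n$ by $KH_a(X,\qz)$.

\begin{conj}[Kato \cite{K}]\label{conj}
If $X$ is proper, smooth and connected over $F$, then $KH_0(X,\nz)\simeq\nz$
and $KH_a(X,\nz)=0$ for $a>0$.
\end{conj}

For curves this is the classical description of the Brauer group of a global
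function field. Kato settled the case of surfaces, and Colliot-Th\'el\`ene
\cite{CT} and Suwa \cite{Su} treated degrees $a\le3$ with divisible
coefficients. The main theorem of Jannsen and Saito \cite[Theorem 0.3]{JS}
proves the statement with $\qz$-coefficients for $X$ projective of dimension $d$
and $a\le t$, provided $t\le4$ or one of two resolution hypotheses
$\mathbf{(RS)}_d$, $\mathbf{(RES)}_{t-2}$ holds (see \S6). It does the same for
$\bZ/\ell^n\bZ$, granting the Bloch--Kato conjecture. Jannsen \cite{J} gave a
second proof under resolution.

The simplest proof known to us is that of Kerz and Saito \cite{KS1}. They argue
by induction on Kato homology, using configuration complexes of normal crossing
divisors and pullback maps constructed by intersection theory. Gabber's refined
alterations then give the prime-to-$p$ part unconditionally. Their $p$-part
still needs resolution, which for $a\le 4$ is supplied by \cite{CJS}.
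Resolution in characteristic $p$ has very recently been announced (see
\cite{PS} and Remark 2 there); we make no use of it.

We prove the theorem of Jannsen and Saito with its hypotheses removed:

\begin{thm}\label{main}
Let $X$ be proper, smooth and connected over $F$, and let $M$ be $\qz$ or $\nz$
for any $n\ge1$. Then $KH_0(X,M)\simeq M$ and $KH_a(X,M)=0$ for all $a>0$.
\end{thm}

The Bloch--Kato conjecture, now a theorem, is needed only for $M=\nz$. By the
argument of \cite[\S6]{JS}, it follows that the cycle map
$\mathrm{CH}^d(X,q;\nz)\to H^{2d-q}_\et(X,\nz(d))$, where $d=\dim X$, is
bijective for all $q\ge0$ and all $n$.

Let $X^\an$ be the Berkovich space of $X$ for the trivial absolute value on
$F$. For $X$ as in Theorem \ref{main} it is contractible (\S1). So the theorem
is a special case of the next one and its direct limit over $n$.

\begin{thm}\label{comp}
For every scheme $X$ over $F$ and every $n\ge1$,
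$$KH_a(X,\nz)\simeq\Hom\big(H^a_c(X^\an,\nz),\qz\big).$$
\end{thm}

Here is the strategy. The right hand side is a homology theory $W$, and there is
a morphism $H\to W$ with a relative theory $R$ (\S2). It suffices to prove
\begin{equation}\label{goal}
R_a(x)=0\qquad\text{for }a\le\dim x,
\end{equation}
for then the niveau spectral sequence of $W$ has a single row, which is Kato's
complex. On the complement of a simple normal crossing divisor, hypersurface
sections show that every class in $R_a$ is supported in dimension $<a$ (\S3).
To reach this situation we take a Galois alteration $X'$ with group $\Gamma$ and
form
$$\tX=(X'\times C)/\Gamma,$$
where $C$ is a projective curve on which $\Gamma$ acts freely (\S4). Unlike
$X'/\Gamma$, this variety is smooth. Since $C^\an$ is contractible, the theory
$W$ cannot tell it from a resolution. No degree has to be inverted, so all
primes are treated alike.

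Thus the proof needs no analysis of higher differentials, no weight or
configuration complexes, no pullback on Kato homology, and neither \cite{CJS}
nor Gabber's theorem. Apart from the facts on \'etale cohomology common to all
the proofs, it quotes de Jong's theorem and the foundations of Berkovich's
theory. It is complete at the end of \S5. In \S6, which is a supplement, the
same ideas give a short proof of the axiomatic version \cite[Theorem 0.4]{JS}
over perfect fields.

Several ingredients are due to others. The contraction in \S1 is that of
Berkovich \cite{Be3} and Thuillier \cite[Theorem 3.26]{T}; we include a direct
proof. The weight argument and the induction in Proposition \ref{support}(1)
adapt the verification of the Lefschetz condition in \cite[\S3]{JS}. The curve
$C$ comes from the Godeaux--Serre construction \cite{Se}. Berkovich
\cite{Be3,Be4} combined his contraction with Galois alterations, and compared
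the $\ql$-cohomology of $X^\an$ with \'etale cohomology. Comparisons of Kato
homology with weight homology, under resolution or away from $p$, appear in
\cite{JS,J,KS2}. It is reported in \cite{KS2} that Thuillier recovered the
geometric results of that paper from Berkovich spaces. What we believe to be new
is the use of $\tX$ in place of a resolution, and the resulting proof of
\eqref{goal}.

\section{Contraction Lemma}

Let $k$ be a field with the trivial absolute value. Let $L\supset k$ be a
complete non-archimedean field whose absolute value is trivial on $k$; we allow
$L=k$. For a scheme $X$ over $L$, a point $x$ of $X^\an$ is a point of $X$
together with an absolute value on its residue field extending that of $L$. The
completed residue field is denoted $\cH(x)$. For $X=\Spec\,A$, the points are
the multiplicative seminorms $f\mapsto|f(x)|$ on $A$, with the topology of
pointwise convergence.

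The space $X^\an$ is locally compact Hausdorff of dimension at most $\dim X$.
Open immersions, closed immersions and proper morphisms induce maps of the same
kind \cite[\S\S3.4--3.5]{Be1}. Cohomology of topological spaces means sheaf
cohomology; with constant coefficients it is homotopy invariant.

\begin{lem}\label{contract}
Let $X$ be proper, smooth and geometrically connected over $k$. There is a
homotopy $h_r:X_L^\an\to X_L^\an$, $0\le r\le1$, such that:
\begin{itemize}
\item[(1)] $h_0$ is the identity and $h_1$ is constant;
\item[(2)] for $r>0$, the image of $h_r$ lies over the generic point of $X_L$;
\item[(3)] $h_r$ commutes with the $k$-automorphisms of $X$ and with the
isometric $k$-automorphisms of $L$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Spec\,A\subset X$ be a non-empty open subset with \'etale coordinates. Let
$K(A)\subset X_L^\an$ be the compact set of seminorms on $A\otimes_kL$ that are
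bounded by $1$ on $A$, that is, of points whose centre on $X$ lies in
$\Spec\,A$. By the valuative criterion, finitely many such sets cover
$X_L^\an$. Taylor expansion in the coordinates is a ring homomorphism
$A\to A[[s_1,\dots,s_d]]$, $f\mapsto\sum_ID_If\cdot s^I$, which we extend
$L$-linearly. For $x\in K(A)$ put
\begin{equation}\label{gauss}
|f(h_r(x))|=\sup_I|D_If(x)|\,r^{|I|}\qquad(f\in A\otimes_kL,\ \ 0^0=1).
\end{equation}

Write $f\ne0$ as $\sum a_i\otimes\lambda_i$ with the $a_i$ linearly independent
over $k$, and set $\|f\|=\max|\lambda_i|$. Then $|D_If(x)|\le\|f\|$ for all $I$.
We claim that there is an $N$ such that, at each $x\in K(A)$, equality holds for
some $I$ with $|I|\le N$. We may assume $\|f\|=1$. Then the reduction $\tilde f$
of $f$ is a non-zero element of $A\otimes_k\tilde L$, where $\tilde L$ is the
residue field. This ring is smooth and geometrically integral over $\tilde L$,
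so the Taylor series of $\tilde f$ vanishes at no geometric point. Hence
finitely many $D_I\tilde f$ generate the unit ideal, and the claim follows.

Consequently \eqref{gauss} is a maximum over $|I|\le N$. It is therefore
continuous in $(x,r)$, positive for $r>0$, and equal to $\|f\|$ for $r=1$. It is
multiplicative in $f$: for $r<1$ because it is a Gauss norm, and for $r=1$ by
continuity. So it defines a homotopy on $K(A)$ with properties (1) and (2).

A change of coordinates acts on $A[[s]]$ by a substitution with coefficients in
$A$ and no constant terms. Neither this substitution nor its inverse increases
\eqref{gauss}. Thus $h_r$ does not depend on the coordinates. It is also
compatible with shrinking $\Spec\,A$. Hence the local homotopies glue and
satisfy (3).
\end{proof}

\begin{cor}\label{acyclic}
Let $X$ be proper, smooth and connected over $k$, and let $M$ be an abelian
group.
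\begin{itemize}
\item[(1)] $H^0(X^\an,M)=M$ and $H^a(X^\an,M)=0$ for $a>0$.
\item[(2)] If $X_0\subset X$ is open and dense, and $j:X_0^\an\to X^\an$ is the
inclusion, then $M\to Rj_*M$ is an isomorphism.
\end{itemize}
\end{cor}

\begin{proof}
Replacing $k$ by $H^0(X,\mathcal O_X)$ does not change $X^\an$, so Lemma
\ref{contract} applies with $L=k$. This gives (1).

For (2), let $\Omega$ be an open neighbourhood of a point $x\in X^\an$. Choose a
smaller one $\Omega'$, and $\epsilon>0$, such that $h_r(\Omega')\subset\Omega$
for $r\le\epsilon$. By \ref{contract}(2), $h_\epsilon$ maps $\Omega'$ into
$\Omega\cap X_0^\an$. The resulting maps $\Omega'\to\Omega$ and
$\Omega'\cap X_0^\an\to\Omega\cap X_0^\an$ are homotopic to the inclusions.
Hence $h_\epsilon^*$ provides an inverse to the map on stalks
$\varinjlim H^a(\Omega,M)\to\varinjlim H^a(\Omega\cap X_0^\an,M)$.
\end{proof}

\section{Three homology theories}

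In \S\S2--5 the base field is $F$. Fix a prime $\ell$, which may be $p$. Put
$\Lam_n=\bZ/\ell^n\bZ$, $\Lam=\ql/\zl$ and $M^\vee=\Hom(M,\qz)$. The group
$H_a(X)=\varinjlim H_a(X,\Lam_n)$ is the Pontryagin dual of the finitely
generated $\zl$-module $H^a_c(X,\zl)$. For $U$ smooth of pure dimension $d$,
duality gives
\begin{equation}\label{duality}
H_a(U,\Lam_n)\simeq H^{2d+1-a}(U_\et,\Lam_n(d))
\end{equation}
(\cite{JSS}, \cite[Lemmas 1.5 and 1.7]{KS1}). We need three standard facts.

\begin{itemize}
\item[(E1)] \emph{If $U$ is smooth affine of pure dimension $d$, then
$H^a_c(U,\Lam_n)=0$ for $a<d$. Hence $H^a_c(U,\zl)$ is torsion free for
$a\le d$.} By \eqref{duality} this is the affine Lefschetz theorem; for $\ell=p$
see \cite[Lemma 2.1]{Su}.

\item[(E2)] \emph{If $X$ is projective, smooth and connected, then the map
$H^*(\Spec\,F,\ql)\to H^*(X,\ql)$ is bijective.} Indeed, $1$ is not an
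eigenvalue of Frobenius on $H^i(X_{\overline F},\ql)$ for $i>0$, by \cite{D}
and, for $\ell=p$, by \cite{KM}. See \cite[\S2]{CTSS}.

\item[(E3)] \emph{If $g:U'\to U$ is a proper surjection between smooth connected
schemes of the same dimension $d$, then $H^a_c(U,\ql)\to H^a_c(U',\ql)$ is
injective.} Under \eqref{duality}, pullback with compact supports is dual to the
trace $g_*$, and $g_*g^*=\deg g$ on $H^*(U_\et,\Lam_n(d))$. The last identity
can be checked on sheaves at the generic point, where $g_*$ is the norm (see
\cite{JSS} for $\ell=p$).
\end{itemize}

Let $\pi$ be the projection from the \'etale site of the analytic space $X^\an$
to its underlying topological space. We quote two results of Berkovich, valid
for all torsion coefficients and for the trivial absolute value.

\begin{itemize}
\item[(B1)] \emph{The stalk of $R^b\pi_*\Lam_n$ at $x$ is the Galois cohomology
group $H^b(\cH(x),\Lam_n)$} \cite[Proposition 4.2.4]{Be2}.
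\item[(B2)] \emph{There is a natural isomorphism
$H^a_c(X_\et,\Lam_n)\simeq H^a_c(X^\an,R\pi_*\Lam_n)$}
\cite[\S5.2 and Corollary 7.1.4]{Be2}.
\end{itemize}

By (B1) we have a distinguished triangle
$\Lam_n\to R\pi_*\Lam_n\to\tau_{\ge1}R\pi_*\Lam_n$ on $X^\an$. It is
contravariant in $X$ and commutes with restriction to open and to closed
subschemes.

\begin{defn}
Put
$$W_a(X,\Lam_n)=H^a_c(X^\an,\Lam_n)^\vee,\qquad
R_a(X,\Lam_n)=H^a_c(X^\an,\tau_{\ge1}R\pi_*\Lam_n)^\vee,$$
and let $W_a(X)$ and $R_a(X)$ be the direct limits over $n$.
\end{defn}

These are homology theories. By (B2), the triangle gives a long exact sequence
\begin{equation}\label{les}
\cdots\to W_{a+1}(X)\to R_a(X)\to H_a(X)\overset{\gamma}{\to}W_a(X)\to
R_{a-1}(X)\to\cdots,
\end{equation}
natural for proper morphisms and open immersions, in which $\gamma$ is a
morphism of homology theories. We have $R_a(X)=0$ for $a\le0$, and $W_a(X)=0$
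for $a>\dim X$. If $X$ is proper, smooth and connected, Corollary
\ref{acyclic}(1) shows that $W_*(X)$ is $\Lam$ placed in degree $0$.

\section{Log pairs}

\begin{defn}
A \emph{log pair} $(X,Y)$ consists of a smooth projective scheme $X$ of pure
dimension and a union $Y=Y_1\cup\dots\cup Y_m$ of smooth divisors, possibly
empty or disconnected, any $r$ of which meet in a smooth subscheme of pure
codimension $r$ or not at all. Its \emph{complement} is $X-Y$. A smooth divisor
$A$ is \emph{transversal} if adjoining it to the $Y_i$ gives a log pair.

A homology class on a scheme is \emph{supported in dimension $<a$} if it comes
from a closed subscheme of dimension $<a$.
\end{defn}

We use Bertini's theorem in the following form (see \cite[Theorem 1.3]{P} for
finite fields). Given finitely many smooth locally closed subschemes and
finitely many closed points of a projective space, some hypersurface is
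transversal to the former and avoids the latter. In particular every log pair
has a transversal ample divisor, which is empty if $\dim X=0$.

\begin{prop}\label{support}
Let $(X,Y)$ be a log pair of dimension $d$ with complement $V$.
\begin{itemize}
\item[(1)] If $A$ is a transversal ample divisor, then $R_a(V-A)=0$ for
$a\le d$.
\item[(2)] For every $a$, each class in $R_a(V)$ is supported in dimension $<a$.
\end{itemize}
\end{prop}

\begin{proof}
(1) We may assume $X$ connected and $d\ge1$. Suppose first that $m=0$.

If $d=1$, then $R_1=H_1$ on both $X$ and $A$, by \eqref{les}. The map
$H^1(X,\zl)\to H^1(A,\zl)$ is injective, since its source is torsion free and it
is rationally injective by (E2). Dually, $R_1(A)\to R_1(X)$ is onto. As
$R_0(A)=0$, we get $R_1(X-A)=0$.

If $d\ge2$, then $A$ is connected. So $W_*(X-A)=0$, and $R_a(X-A)=H_a(X-A)$ is
dual to $H^a_c(X-A,\zl)$. This group is torsion by (E2), applied to $X$ and to
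$A$. For $a\le d$ it is torsion free by (E1), and so vanishes.

For $m>0$, put $V'=X-(Y_1\cup\dots\cup Y_{m-1}\cup A)$. In the exact sequence
$$R_a(V')\to R_a(V-A)\to R_{a-1}(V'\cap Y_m)$$
both outer terms vanish for $a\le d$, by induction on $m$.

(2) There is nothing to prove if $d<a$ or $a\le0$. Otherwise
$R_a(V\cap A)\to R_a(V)$ is onto by (1). Since $V\cap A$ is the complement of
the log pair $(A,Y\cap A)$, we conclude by induction on $d$.
\end{proof}

\section{Proof of the Main Theorems}

The following proposition takes the place of resolution of singularities.

\begin{prop}\label{cover}
Let $U$ be the complement of a hypersurface $D$ in $P=\bP^N_F$. There are a log
pair with complement $V$ and a proper morphism $f:V\to U$ such that:
\begin{itemize}
\item[(1)] $f_*:W_a(V)\to W_a(U)$ is bijective for all $a$;
\item[(2)] $f_*:H_a(V)\to H_a(U)$ is surjective for $a\le N$.
\end{itemize}
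\end{prop}

We need a preliminary lemma.

\begin{lem}[Godeaux--Serre]\label{curve}
Every finite group $\Gamma$ acts freely on some smooth, projective,
geometrically connected curve $C$ over $F$.
\end{lem}

\begin{proof}
Let $\Gamma$ act on the projective space $\bP^e$ attached to two copies of the
regular representation. The action is free outside a closed subset of
codimension $\ge2$. Let $B$ be the image of this subset in $\bP^e/\Gamma$. By
Bertini's theorem, $e-1$ successive hypersurface sections of $\bP^e/\Gamma$ cut
out a smooth curve disjoint from $B$. Its preimage $C$ is \'etale over it, hence
smooth. It is geometrically connected because it is a complete intersection in
$\bP^e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
By de Jong's theorem \cite[Theorem 5.13]{dJ}, there are a smooth projective
connected $X'$ with an action of a finite group $\Gamma$, and a
$\Gamma$-invariant generically finite surjection $g:X'\to P$, with the following
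properties. The field $F(X')^\Gamma$ is purely inseparable over $F(P)$. The
divisor $Y'=g^{-1}(D)_{\mathrm{red}}$ has simple normal crossings, and distinct
components of $Y'$ in the same $\Gamma$-orbit are disjoint.

Take $C$ as in Lemma \ref{curve} and put
$$\tX=(X'\times C)/\Gamma,\qquad\widetilde Y=(Y'\times C)/\Gamma.$$
The diagonal action is free, so the quotient map is \'etale. Hence $\tX$ is
smooth, projective and connected, and $(\tX,\widetilde Y)$ is a log pair, with
one smooth divisor for each orbit of components of $Y'$. Let $f:\tX\to P$ be
induced by $g$. The complement of the log pair is $V=f^{-1}(U)$.

(1) Choose a dense open $P_0\subset P$ over which $X'/\Gamma\to P$ is finite and
radicial. The extensions of an absolute value to a normal field extension are
conjugate. Therefore the points of $X'^{\an}$ above a given $x\in P_0^\an$ form
a single $\Gamma$-orbit. For the same reason the map
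$(X'\times C)^\an/\Gamma\to\tX^\an$ is bijective, hence a homeomorphism of
compact spaces. Choose $x'$ above $x$, with stabilizer $\Gamma_{x'}$. The fibre
of $f^\an$ over $x$ is then
$$(C_{\cH(x')})^\an/\Gamma_{x'},$$
which is contractible by Lemma \ref{contract}(1) and (3).

Let $f_0$ be the restriction of $f^\an$ over $P_0^\an$. Proper base change for
topological spaces gives $\Lam_n\simeq Rf_{0*}\Lam_n$. Let $j$ and $\tilde j$ be
the inclusions of $P_0^\an$ in $P^\an$ and of its preimage in $\tX^\an$. By
Corollary \ref{acyclic}(2), applied to $P$ and to $\tX$, the natural maps
$$\Lam_n\to Rj_*\Lam_n\to Rj_*Rf_{0*}\Lam_n=Rf^\an_*R\tilde j_*\Lam_n
\leftarrow Rf^\an_*\Lam_n$$
are isomorphisms. So $\Lam_n\to Rf_*^\an\Lam_n$ is an isomorphism on all of
$P^\an$. Restricting to $U^\an$ and taking cohomology with compact supports
gives (1).

(2) Choose a closed point $c\in C$ and a connected component $U'$ of
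$g^{-1}(U)\times c$. The proper surjection $U'\to U$ factors through $V$. By
(E3), the kernel of $H^a_c(U,\zl)\to H^a_c(V,\zl)$ is torsion. By (E1) it is
zero for $a\le N$. Now dualize.
\end{proof}

\begin{cor}\label{affine}
For $U$ as in Proposition \ref{cover} and $a\le N$, each class in $R_a(U)$ is
supported in dimension $<a$.
\end{cor}

\begin{proof}
By Proposition \ref{cover} and the four lemma applied to \eqref{les}, the map
$f_*:R_a(V)\to R_a(U)$ is onto. Apply Proposition \ref{support}(2) and push the
support forward.
\end{proof}

We can now prove \eqref{goal}.

\begin{thm}\label{generic}
Let $x$ be a point of dimension $d$ on a scheme over $F$. Then $R_a(x)=0$ for
$a\le d$. Consequently $\gamma:H_a(x)\to W_a(x)$ is bijective for $a\le d$.
\end{thm}

\begin{proof}
The groups depend only on $\kappa(x)$. Since $F$ is perfect, we may assume that
$x$ is the generic point of a hypersurface $Z\subset\bP^{d+1}_F$. The
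complements $U$ of hypersurfaces not containing $x$ form a basis of
neighbourhoods of $x$. Represent a given class by $\beta\in R_a(U\cap Z)$, and
consider the exact sequence
$$R_{a+1}(U-Z)\overset{\partial}{\to}R_a(U\cap Z)\to R_a(U).$$
By Corollary \ref{affine}, the image of $\beta$ in $R_a(U)$ is supported in
dimension $<d$. It therefore vanishes after shrinking $U$ around $x$, and then
$\beta=\partial\beta'$ for some $\beta'$. By the same corollary, $\beta'$ is
supported on a closed subset of $U-Z$ of dimension $\le d$. The closure of this
subset does not contain $x$. Shrinking $U$ once more kills $\beta'$, and hence
$\beta$. The last assertion follows from \eqref{les}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{comp} with coefficients
$\qz$]
For $a<\dim x$ we have $W_a(x)\simeq H_a(x)=0$, by Theorem \ref{generic} and
(E1). For $a>\dim x$ we have $W_a(x)=0$ for dimension reasons. So the spectral
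sequence \eqref{niveau} for $W$ is concentrated in the row $b=0$. By Theorem
\ref{generic}, $\gamma$ identifies this row with Kato's complex. Hence
$$KH_a(X,\Lam)\simeq W_a(X)\qquad\text{for all $X$ and $a$}.$$
If $X$ is proper, smooth and connected, the right hand side is $\Lam$ for $a=0$
and zero otherwise. Take the direct sum over all primes $\ell$.
\end{proof}

\section{Results with finite coefficients}

It suffices to treat the coefficients $\Lam_n$. Let $\dim x=d$. For $T=H$ and
$T=W$ there are exact sequences, compatible with $\gamma$,
\begin{equation}\label{coeff}
0\to T_{a+1}(x)/\ell^n\to T_a(x,\Lam_n)\to T_a(x)[\ell^n]\to0.
\end{equation}
The norm residue theorem (Rost and Voevodsky \cite{V}; Bloch, Gabber and Kato
\cite{BK} for $\ell=p$) says that
$K^M_d(\kappa(x))/\ell^n\simeq H^d(\kappa(x),\Lam_n(d))$ for all $n$. By
\eqref{duality}, it follows that $H_{d+1}(x)\simeq K^M_d(\kappa(x))\otimes\Lam$
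is divisible. Since $W_{d+1}(x)=0$, Theorem \ref{generic} and \eqref{coeff} show
that
$$\gamma:H_a(x,\Lam_n)\to W_a(x,\Lam_n)\quad\text{is bijective for }a\le d.$$
The spectral sequence for $W(-,\Lam_n)$ therefore degenerates exactly as in \S4,
and $KH_a(X,\Lam_n)\simeq W_a(X,\Lam_n)$. This proves Theorem \ref{comp}.
Theorem \ref{main} follows by Corollary \ref{acyclic}(1).\qed

\section{Other homology theories}

Let $k$ be any field, and let $H$ now denote a homology theory on schemes over
$k$ such that $H_a(x)=0$ for $a<\dim x$. Write $KC(X)$ for the row $b=0$ of
\eqref{niveau} and $KH_a(X)$ for its homology. The edge map
$\varepsilon:H_a\to KH_a$ is a morphism of homology theories. Put
$\Lam=H_0(\Spec\,k)$. As in \cite[Theorem 0.4]{JS}, we assume the following for
every smooth projective connected $X$ of dimension $d$ and every smooth ample
divisor $A\subset X$.
\begin{itemize}
\item[(H1)] $H_0(X)\to\Lam$ is bijective if $d=0$ and injective if $d=1$.
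\item[(H2)] If $d\ge2$, then $H_a(X-A)=0$ for $a\le d$.
\item[(H3)] If $d=1$, then $H_0(X-A)=0$ and $H_1(X-A)\to H_0(A)$ is injective.
\end{itemize}

\begin{thm}\label{axiomatic}
Let $X$ be smooth, projective and connected over $k$, and let $q\ge1$. Suppose
that $X-N$ is the complement of a log pair for every closed $N\subset X$ of
dimension $\le q-2$. Then $KH_q(X)=0$.
\end{thm}

Condition $\mathbf{(RS)}_d$ of \cite{JS} includes the statement that every
smooth variety of dimension $\le d$ is the complement of a log pair. So it
implies the hypothesis when $\dim X\le d$. Condition $\mathbf{(RES)}_s$ concerns
the complement $U$ of a log pair and a regular integral closed $S\subset U$ of
dimension $\le s$. It provides a log pair with complement $U$ in which the
closure of $S$ is regular and transversal to the boundary, and it holds for
$s\le2$ by \cite{CJS}. If $k$ is perfect, blowing up this closure gives a log
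pair with complement $U-S$. Removing the strata of $N$ one at a time, we see
that $\mathbf{(RES)}_{q-2}$ also implies the hypothesis. Thus Theorem
\ref{axiomatic} contains \cite[Theorem 0.4]{JS} for perfect $k$. For imperfect
$k$ we obtain only its case $\mathbf{(RS)}_d$.

\begin{proof}
We use the graph complex of \cite{JS}. For a log pair $(X',Y)$ of dimension $d$
with complement $V$, let $Y^{(i)}$ be the disjoint union of the $i$-fold
intersections of the $Y_j$, with $Y^{(0)}=X'$. Let $G_a(X',Y)$ be the homology
of the complex $\Lam^{\pi_0(Y^{(\bullet)})}$ with the alternating differential.
It vanishes for $a>d$. The sequence
$$\cdots\to KC(Y^{(1)})\to KC(Y^{(0)})\to KC(V)\to0$$
is exact, as one checks point by point. Hence $\varepsilon$, followed by
pushforward from each stratum to $\Spec\,k$, defines
$\gamma:H_a(V)\to G_a(X',Y)$. For a transversal divisor $Z$, this maps the
localization sequence of $V\cap Z\subset V$, up to sign, to the exact sequence
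$$\cdots\to G_a(Z,Y\cap Z)\to G_a(X',Y)\to G_a(X',Y\cup Z)\to
G_{a-1}(Z,Y\cap Z)\to\cdots.$$

\emph{Step 1. For $A$ transversal and ample, $\gamma:H_a(V-A)\to G_a(X',Y\cup A)$
is bijective for $a\le d$, and hence surjective for all $a$.} If $Y$ is empty,
this follows at once from (H1)--(H3). In general, use the five lemma and the
induction on $m$ from Proposition \ref{support}(1).

\emph{Step 2. A class $\beta\in H_a(V)$ with $\gamma\beta=0$ is supported in
dimension $<a$.} We may assume $d\ge a$. By Step 1, $\beta$ vanishes on $V-A$,
so it comes from some $\beta'\in H_a(V\cap A)$. The class $\gamma\beta'$ is the
boundary of an element of $G_{a+1}(X',Y\cup A)$, and this element lifts to
$H_{a+1}(V-A)$ by Step 1. Correcting $\beta'$ by the boundary of the lift, we
get $\gamma\beta'=0$. Conclude by induction on $d$.

\emph{Step 3. If $V\simeq X-N$ with $\dim N\le q-2$, then $G_q(X',Y)=0$.} By
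Corollary \ref{acyclic}(1) for $X$ and the bound on $\dim N^\an$, we have
$H^a_c(V^\an,\bZ)=0$ for $a\ge q$. By the same corollary for the strata of
$(X',Y)$, and Mayer--Vietoris for closed sets, $H^*_c(V^\an,\bZ)$ is the
cohomology of the dual of the finite free complex $\bZ^{\pi_0(Y^{(\bullet)})}$.
That complex is therefore homotopy equivalent to one concentrated in degrees
$<q$. Tensor with $\Lam$.

\emph{Step 4.} Represent $\alpha\in KH_q(X)$ by a class in $H_q(Z-Z')$, where
$Z'\subset Z\subset X$ are closed of dimensions $\le q-1$ and $\le q$. Since
$\alpha$ is a cycle, the boundary of this class in $H_{q-1}(Z')$ vanishes
outside a closed subset $N\subset Z'$ of dimension $\le q-2$. So the class
extends to $Z-N$, and yields $\beta\in H_q(X-N)$ with
$\varepsilon\beta=\alpha|_{X-N}$. By Steps 3 and 2, $\beta$ is supported in
dimension $<q$, whence $\varepsilon\beta=0$. Finally $KH_q(X)\to KH_q(X-N)$ is
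injective, because $KH_q(N)=0$. So $\alpha=0$.
\end{proof}

\end{document}
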